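\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\s}{\sigma}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ind}{\mathbf 1}

\title{Dobrushin states without reflection symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider ferromagnetic spin systems on $\Z^d$, $d\geq3$, and on amenable groups, and we ask whether their two phases can meet along a rigid interface. The existing results are either perturbative or rely on a mirror symmetry. We prove that every translation-invariant summable Ising ferromagnet on $\Z^d$ has Dobrushin states, hence infinitely many extremal Gibbs measures, as soon as $\beta J\geq1$ in two linearly independent directions. The other couplings are arbitrary, and they may be replaced by any attractive many-body interaction if the field is tuned to coexistence. We also obtain Dobrushin states on every Cayley graph of an amenable group with first Betti number at least three, and for the hard-core model on $\Z^3$. The main tool is a chessboard-type estimate in which reflecting a contour is replaced by sorting all of its translates.
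\end{abstract}

\section{Introduction}

We consider lattice systems with two spin values and an \textit{attractive} interaction, that is, one that favors agreement between spins. The basic example is the Ising ferromagnet on $\Z^d$, in which sites $x$ and $y$ are coupled with strength $J(y-x)\geq0$. A second one is the hard-core lattice gas, which becomes attractive once the odd sites are summed out.

At low temperature these systems have two homogeneous phases. For the nearest-neighbor Ising model on $\Z^2$, every Gibbs measure is a mixture of the two~\cite{Aiz80,Hig81}, and the same holds for the planar hard-core model~\cite{GH00}. In dimension three the picture changes. Dobrushin~\cite{Dob72} found Gibbs measures of the nearest-neighbor Ising model in which one phase lies below a horizontal plane and the other lies above it. Such measures are now called \textit{Dobrushin states}.

Van Beijeren~\cite{vB75} explained their existence in a simple way: the interface is rigid whenever a single horizontal layer would be ordered in isolation. This criterion does not involve the couplings between the layers. Its proof, however, folds the lattice along the layer, so the layer has to be a mirror plane of the model. The recent theorem of Jiang and Lang~\cite{JL26}, which gives rigidity at all subcritical temperatures for the nearest-neighbor model in $d\geq4$, uses the same fold together with reflection positivity. A generic coupling function $J$ has no mirror plane at all. Neither, typically, does the Cayley graph of an amenable group, where the invariant Gibbs measures are completely known~\cite{Rao20} but the non-invariant ones are much less understood than on hyperbolic lattices~\cite{SS90}. To our knowledge it has remained open whether every irreducible summable ferromagnet on $\Z^3$ has a Dobrushin state at any temperature.

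The goal of this paper is to settle this question. We show that a strongly coupled layer forces a rigid interface, with no symmetry assumption and \textit{whatever the other attractive interactions are}. On $\Z^d$ the condition is
\[
 \beta\min\{J(a),J(b)\}\geq1\qquad\text{for two linearly independent vectors }a,b.
\]
The remaining couplings may be much larger than $J(a)$ and $J(b)$, and they need only be summable. The constant $1$ should be compared with van Beijeren's $\frac12\log(1+\sqrt2)\approx0.44$ in the mirror-symmetric case.

The proof is a Peierls argument inside one layer. The rest of the system acts on the layer in an unknown way, so the interior of a contour can be neither flipped nor shifted. We use instead the fact that a closed contour is left as often as it is entered along every lattice direction. Take one copy of the system for each translate of the contour, and sort the spins of these copies site by site. On every edge of the layer, opposite disagreements then cancel, while attractivity prevents any other term of the energy from increasing. The multiple functions theorem~\cite{AK96,RS93} shows that no entropy is lost. This yields the classical Peierls bound, which forces each layer to be almost full or almost empty. Between a full region and an empty one there must therefore be a sharp jump.

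Apart from correlation inequalities, two approaches to rigid interfaces have been developed. The \textit{perturbative approach} of~\cite{Dob72} was extended to Widom--Rowlinson models~\cite{BLPO79}, to the Falicov--Kimball model~\cite{DMN00} and to random-cluster models~\cite{GG02}. Its most general forms are due to Holick\'y, Koteck\'y and Zahradn\'ik~\cite{HKZ88,HKZ02}. They need no symmetry, but they concern short-range interactions on $\Z^d$, make assumptions on the ground-state interfaces, and give a temperature threshold that depends on the whole interaction. The second approach~\cite{SV07} uses the chessboard estimates of \textit{reflection positivity}~\cite{FILS78}. Our bound plays the role of those estimates, and we use it in a forbidden gap argument in the spirit of~\cite{BK06}. Sorting several copies of an attractive system is not a new idea. Ruozzi~\cite{Ruo12} used it to compare partition functions of graph covers, and it is related to Sheffield's cluster swapping~\cite{She05} and to the construction of plane-like ground states from minima of translates~\cite{CL05}. A vanishing field with opposite signs in two half-spaces, which we use to create the interface, also appears in~\cite{JL26}.

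Section~\ref{sec:model} defines the models and states our results. Section~\ref{sec:aux} introduces contours and proves the sorting estimate. The main theorems are proved in Section~\ref{sec:proof}, assuming three propositions whose proofs occupy Section~\ref{sec:auxproofs}. Section~\ref{sec:future} lists what remains open, and Appendix~\ref{sec:app} verifies two routine facts.

\section{Model description and main results}
\label{sec:model}

Let $\G$ be a countable amenable group with identity $o$. The reader may keep $\G=\Z^d$ in mind. The configuration space is $\cX:=\{0,1\}^\G$, and $\G$ acts on it by $(g\s)(x):=\s(g^{-1}x)$. A function $V$ on $\cX$ is \textit{submodular} if
\[
 V(\s\vee\s')+V(\s\wedge\s')\leq V(\s)+V(\s')\qquad\text{for all }\s,\s'\in\cX,
\]
where $\vee$ and $\wedge$ are the sitewise maximum and minimum.

An \textit{interaction} is a family $\Phi=(\Phi_B)$ of real functions on $\cX$, indexed by the finite sets $B\subset\G$, such that $\Phi_B$ depends only on the spins in $B$ and
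\[
 \Phi_{gB}(g\s)=\Phi_B(\s),\qquad \sum_{B\ni o}\|\Phi_B\|_\infty<\infty .
\]
It is \textit{attractive} if every $\Phi_B$ is submodular. Given a bounded \textit{field} $h:\G\to\R$, the Hamiltonian in a finite set $\La$ is
\begin{equation}\label{eq:ham}
 H_{\La,h}(\s):=\sum_{B\cap\La\neq\emptyset}\Phi_B(\s)-\sum_{x\in\La}h(x)\s(x).
\end{equation}
The inverse temperature is included in $\Phi$ and $h$. A \textit{Gibbs measure} is a probability measure on $\cX$ whose conditional law in every finite $\La$, given the spins outside, is proportional to $e^{-H_{\La,h}}$. We identify a real number with the corresponding constant field.

Let $S\subset\G\setminus\{o\}$ be finite and symmetric. We denote by $\Phi^S$ the interaction whose only nonzero terms are
\[
 \Phi^S_{\{x,xs\}}(\s):=\ind\{\s(x)\neq\s(xs)\},\qquad x\in\G,\ s\in S.
\]
For $\kappa>0$, we say that $\Phi$ has \textit{strength $\kappa$ on $S$} if $\Phi-\kappa\Phi^S$ is attractive. In particular, $\Phi$ is then attractive.

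The \textit{Ising ferromagnet} is specified by $\beta>0$ and a summable function $J:\G\setminus\{o\}\to[0,\infty)$ with $J(g)=J(g^{-1})$. In the spin variables $2\s-1$ its energy is the usual one, and up to constants
\[
 \Phi_{\{x,y\}}(\s)=2\beta J(x^{-1}y)\,\ind\{\s(x)\neq\s(y)\},\qquad h=0.
\]
It has strength $2\beta\min_SJ$ on any $S$ on which $J>0$. The Ising model on a Cayley graph is the case in which $J$ is the indicator function of the symmetric generating set.

\begin{defi}[Dobrushin states]\label{def:dob}
A \emph{layering} of $\G$ is a subgroup $P\leq\G$ together with a surjective homomorphism $\varphi:P\to\Z$. For $\delta<1/2$, a Gibbs measure $\nu$ is a \emph{$\delta$-Dobrushin state} for this layering if it is invariant under $\ker\varphi$ and, for all $x\in P$,
\[
 \nu(\s(x)=1)\geq1-\delta\ \text{ if }\varphi(x)\leq0,\qquad
 \nu(\s(x)=1)\leq\delta\ \text{ if }\varphi(x)\geq1 .
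\]
\end{defi}

\subsection{Existence of Dobrushin states}

Our main result is the following.

\begin{thm}[Dobrushin states for attractive interactions]\label{thm:main}
Let $\G$ be a countable amenable group with a layering $(P,\varphi)$. Let $S\subset\ker\varphi\setminus\{o\}$ be a finite symmetric set that generates a subgroup $M$ of superlinear growth, and let $\delta\in(0,1/2)$. There exists $\kappa_0$, depending only on $(M,S)$ and $\delta$, such that for every interaction $\Phi$ with strength $\kappa\geq\kappa_0$ on $S$ the following statements hold:
\begin{itemize}
\item[(i)] There is a constant field $h_c$ at which $\Phi$ has a $\delta$-Dobrushin state and infinitely many extremal Gibbs measures.
\item[(ii)] If $\Phi$ is invariant under $\s\mapsto1-\s$, then one can take $h_c=0$.
\end{itemize}
Furthermore, if $S=\{a^{\pm1},b^{\pm1}\}$ and $M\cong\Z^2$, then (i) and (ii) hold for every $\kappa\geq2$, with $\delta=\frac13e^{-3(\kappa-2)}$.
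\end{thm}

\begin{cor}[Ising ferromagnets on $\Z^d$]\label{cor:zd}
Consider an Ising ferromagnet on $\Z^d$, $d\geq3$, and linearly independent $a,b\in\Z^d$ with $\beta\min\{J(a),J(b)\}\geq1$. For every surjective homomorphism $\varphi:\Z^d\to\Z$ vanishing on $a$ and $b$, there is a $\frac13$-Dobrushin state. In particular, every ferromagnet whose couplings generate $\Z^d$ has infinitely many extremal Gibbs measures at all sufficiently low temperatures.
\end{cor}

For example, take couplings $J_1$ between nearest neighbors of $\Z^3$ and $J_2$ between next-nearest neighbors. There is a Dobrushin state normal to $(1,1,1)$ whenever $\beta J_2\geq1$, however large $J_1$ is. By contrast, for $J_2=0$ tilted interfaces fluctuate like a Gaussian free field at low temperature~\cite{LL26}.

\begin{cor}[Ising model on Cayley graphs]\label{cor:groups}
Let $\G$ be a finitely generated amenable group.
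\begin{itemize}
\item[(i)] If the abelianization of $\G$ has rank at least three, then on \emph{every} Cayley graph of $\G$ the Ising model has Dobrushin states for all large $\beta$.
\item[(ii)] Suppose that $\G$ contains a polycyclic subgroup of Hirsch length at least three. This holds if $\G$ has polynomial growth of degree at least three. Then there are $a,b\in\G$ such that, on every Cayley graph whose generators include $a$ and $b$, the Ising model has Dobrushin states for all $\beta\geq1$.
\end{itemize}
In both cases there are infinitely many extremal Gibbs measures.
\end{cor}

The method does not require pair couplings, as our last result shows. In the \textit{hard-core model} on $\Z^d$ with activity $\lambda>0$, no two neighboring sites are both occupied, and each particle has weight $\lambda$. Let $\ell(x):=x_1+\dots+x_d$, and call $x$ even or odd according to the parity of $\ell(x)$.

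\begin{thm}[Dobrushin states of the hard-core model]\label{thm:hc}
Let $d\geq3$ and $\varepsilon>0$. For all sufficiently large $\lambda$, the hard-core model on $\Z^d$ has a Gibbs measure that is invariant under $\ker\ell$ and in which every even site with $\ell\leq0$ and every odd site with $\ell\geq3$ is occupied with probability at least $1-\varepsilon$. Moreover, the model has infinitely many extremal Gibbs measures.
\end{thm}

The planes $\{\ell=\mathrm{const}\}$ are not mirror planes of $\Z^d$. We have not found Theorem~\ref{thm:hc} in the literature, although the perturbative theory of~\cite{HKZ88} could presumably be adapted to this particular model.

\section{Definitions and auxiliary results}
\label{sec:aux}

Throughout this section, $\Phi$ is an attractive interaction. Section~\ref{sec:max} recalls the consequences of attractivity that we need, Section~\ref{sec:contours} defines contours, and Section~\ref{sec:sorting} contains the sorting estimate.

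Every subgroup $M\leq\G$ is amenable. It therefore has a \textit{F\o lner sequence}, that is, a sequence of nonempty finite sets $F\subset M$ with $|Fg\setminus F|=o(|F|)$ for every $g\in M$. We omit the index of this sequence.

\subsection{Maximal Gibbs measures}
\label{sec:max}

We write $\preceq$ for stochastic domination. The following facts are standard consequences of Holley's inequality and of the summability of $\Phi$; see~\cite[Section~4]{GHM01} and~\cite[Chapters~4 and~7]{Geo11}.
\begin{itemize}
\item[(G1)] The finite-volume measures with all-one and all-zero boundary conditions converge to Gibbs measures $\mu_h^+$ and $\mu_h^-$. Every Gibbs measure $\mu$ for the field $h$ satisfies $\mu_h^-\preceq\mu\preceq\mu_h^+$.
\item[(G2)] The measures $\mu_h^\pm$ are increasing in $h$, and $g^{-1}\mu_h^\pm=\mu_{h(g\,\cdot)}^\pm$ for $g\in\G$. In particular, they are invariant under every translation that preserves $h$.
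\item[(G3)] The measure $\mu_h^+$ is extremal, hence tail trivial. Thus a fixed local event is asymptotically independent of the spins outside a large finite set.
\item[(G4)] If uniformly bounded fields $h_n$ converge pointwise to $h$, then every limit point of Gibbs measures for $h_n$ is a Gibbs measure for $h$.
\end{itemize}
The next lemma is also well known on $\Z^d$. Its short proof is recalled in Appendix~\ref{sec:app}.

\begin{lem}[Comparison of constant fields]\label{lem:fields}
If $r<r'$ are real numbers, then $\mu_r^+\preceq\mu_{r'}^-$.
\end{lem}

\subsection{Contours}
\label{sec:contours}

Let $M\leq\G$ be an infinite subgroup generated by a finite symmetric set $S$. We view $M$ as a graph with edges $\{x,xs\}$, $s\in S$. The \textit{boundary} of a finite set $U\subset M$ is the set of oriented edges
\[
 \partial U:=\{(u,us)~|~u\in U,\ s\in S,\ us\notin U\}.
\]
Let $n_s(U):=|U\setminus Us^{-1}|$ be the number of those of the form $(u,us)$. Since $|U|=|Us|$, we have $|U\setminus Us|=|Us\setminus U|$, and hence
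\begin{equation}\label{eq:balance}
 n_s(U)=n_{s^{-1}}(U),\qquad |\partial U|=\sum_{s\in S}n_s(U).
\end{equation}

A \textit{contour} is a nonempty finite connected set $U\subset M$ such that $M\setminus U$ has no finite component. For $\theta\in(0,1)$ we set
\[
 Q(\theta):=\sum_{U\ni o}\theta^{|\partial U|},\qquad
 Q^*(\theta):=\sum_{U\ni o}|\partial U|\,\theta^{|\partial U|},
\]
where both sums run over contours. The boundary of a contour $U\ni o$ is a minimal edge set separating $o$ from infinity, and it determines $U$. We use the following result of Easo, Severo and Tassion~\cite{EST25}.

\begin{thm}[Number of minimal cutsets]\label{thm:est}
In a Cayley graph of superlinear growth, there is $K<\infty$ such that, for every $n$, at most $K^n$ minimal edge sets of size $n$ separate $o$ from infinity.
\end{thm}

Consequently, if $M$ has superlinear growth, then $Q^*(\theta)<\infty$ for small $\theta$, and $Q(\theta)\to0$ as $\theta\to0$.

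An \textit{observable} is a nonconstant increasing local function $f:\cX\to\{0,1\}$. Its translates are $f_x(\s):=f(x^{-1}\s)$. For example, $f(\s)=\s(o)$ gives $f_x(\s)=\s(x)$. Given an observable, a set $D\subseteq\partial U$ and $c\in\{0,1\}$, we define the event
\[
 E(D,c):=\{f_u=c\text{ and }f_v=1-c\text{ for all }(u,v)\in D\}.
\]

\begin{defi}[Peierls bound]\label{def:peierls}
Let $\eta,\theta\in(0,1)$. A measure $\mu$ satisfies the \emph{$(\eta,\theta)$-Peierls bound} for $f$ if
\[
 \mu(E(D,c))\leq\theta^{|\partial U|}
\]
for every contour $U$, every $c\in\{0,1\}$ and every $D\subseteq\partial U$ with $|\partial U\setminus D|\leq\eta|\partial U|$.
\end{defi}

We allow $D$ to miss a small part of $\partial U$ in order to rule out infinite interfaces inside a layer.

\subsection{Sorting configurations}
\label{sec:sorting}

Given $\s_1,\dots,\s_n\in\cX$, the \textit{sorted configurations} $\s_{(1)}\geq\dots\geq\s_{(n)}$ are defined by
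\[
 \s_{(k)}(x):=\ind\{\s_1(x)+\dots+\s_n(x)\geq k\}.
\]
The \textit{sorting gain} of a function $V$ is
\[
 \Delta[V]:=\sum_{i=1}^nV(\s_i)-\sum_{k=1}^nV(\s_{(k)}).
\]
It is linear in $V$ and vanishes for $V(\s)=\s(x)$. Moreover,
\begin{equation}\label{eq:gainpos}
 \Delta[V]\geq0\qquad\text{if $V$ is submodular.}
\end{equation}
Indeed, the family can be sorted by finitely many replacements of a pair $(\s,\s')$ with $(\s\vee\s',\s\wedge\s')$, and none of them increases the sum of the values of $V$.

The following extension of the Ahlswede--Daykin inequality~\cite{AD78} is due to Rinott and Saks~\cite{RS93} and to Aharoni and Keich~\cite{AK96}.

\begin{thm}[Multiple functions theorem]\label{thm:2n}
Let $\La$ be a finite set, and let $p_1,\dots,p_n,q_1,\dots,q_n$ be nonnegative functions on $\{0,1\}^\La$. If $\prod_ip_i(\s_i)\leq\prod_kq_k(\s_{(k)})$ for all $\s_1,\dots,\s_n$, then
\[
 \prod_{i=1}^n\sum_\s p_i(\s)\leq\prod_{k=1}^n\sum_\s q_k(\s).
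\]
\end{thm}

Applying it to the translates of one event gives our substitute for the chessboard estimate.

\begin{prop}[Sorting estimate]\label{prop:sorting}
Let $h$ be a bounded field invariant under a subgroup $M$, let $E$ be a local event, and let $F\subset M$ be finite and nonempty. Suppose that there are a number $G$ and a finite collection $\cB$ of finite sets such that
\[
 \sum_{B\in\cB}\Delta[\Phi_B]\geq G
\]
for every family $(\s_g)_{g\in F}$ with $\s_g\in gE$ for all $g\in F$. Then $\mu_h^+(E)\leq e^{-G/|F|}$.
\end{prop}

\begin{proof}
Take a finite set $\La$ that contains all $B\in\cB$, and extend configurations on $\La$ by ones. Sorting preserves this boundary condition. By~\eqref{eq:ham} and~\eqref{eq:gainpos}, every family as in the statement satisfies $\Delta[H_{\La,h}]\geq G$. Hence Theorem~\ref{thm:2n} applies with $n=|F|$ and
\[
 p_g:=\ind_{gE}\,e^{-H_{\La,h}},\qquad q_k:=e^{-G/n}\,e^{-H_{\La,h}} .
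\]
Dividing its conclusion by the $n$-th power of the partition function and letting $\La\uparrow\G$, we get $\prod_{g\in F}\mu_h^+(gE)\leq e^{-G}$. By (G2), all the factors are equal to $\mu_h^+(E)$.
\end{proof}

\section{Dobrushin states: Proof of the main theorems}
\label{sec:proof}

In Section~\ref{sec:prelim} we state the Peierls bounds and the resulting gap in the density of a layer. In Section~\ref{sec:interface} we show that such a gap produces an interface. The results of Section~\ref{sec:model} are then deduced in Sections~\ref{sec:proofmain} and~\ref{sec:proofhc}.

\subsection{Preliminaries}
\label{sec:prelim}

The three propositions below are proved in Section~\ref{sec:auxproofs}. In the first and the third, $M$ and $S$ are as in Section~\ref{sec:contours}.

\begin{prop}[Peierls bound for pair couplings]\label{prop:pair}
Suppose that $\Phi$ has strength $\kappa$ on $S$, and let $f(\s)=\s(o)$. For every bounded $M$-invariant field $h$ and every $\eta\in(0,1/2)$, the measure $\mu_h^+$ satisfies the $(\eta,e^{-(1-2\eta)\kappa})$-Peierls bound.
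\end{prop}

To place the hard-core model in our framework, let $\G$ be the group of even sites of $\Z^d$. An odd site $v$ is \textit{covered} if one of its neighbors is occupied. We denote by $B_v$ the set of these neighbors and by $\chi_v(\s):=\max_{x\in B_v}\s(x)$ the indicator that $v$ is covered. The function $\chi_v$ is submodular, so
\begin{equation}\label{eq:hcint}
 \Phi_{B_v}:=\log(1+\lambda)\,\chi_v,\qquad v\text{ odd},
\end{equation}
defines an attractive interaction on $\G$. The next lemma is verified in Appendix~\ref{sec:app}.

\begin{lem}[Summing out the odd sites]\label{lem:even}
The restriction of a hard-core Gibbs measure to the even sites is a Gibbs measure for~\eqref{eq:hcint} at the field $\log\lambda$. Conversely, any such measure extends to a hard-core Gibbs measure by occupying each uncovered odd site independently with probability $\lambda/(1+\lambda)$.
\end{lem}

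For this model we take, with $e_1,\dots,e_d$ the standard basis,
\begin{equation}\label{eq:hcdata}
 M:=\ker\ell,\qquad S:=\{e_i-e_j~|~i\neq j\},\qquad f:=\chi_{e_1}.
\end{equation}
Thus $f_x=\chi_{x+e_1}$.

\begin{prop}[Peierls bound for the hard-core model]\label{prop:hc}
In the setting of~\eqref{eq:hcint} and~\eqref{eq:hcdata}, let $\eta:=1/(4d^2)$. For every bounded $M$-invariant field $h$, the measure $\mu_h^+$ satisfies the $(\eta,(1+\lambda)^{-\eta})$-Peierls bound.
\end{prop}

\begin{prop}[Forbidden gap]\label{prop:gap}
Let $\Phi$ be attractive and let $h$ be a bounded $M$-invariant field. Suppose that $\mu_h^+$ satisfies the $(\eta,\theta)$-Peierls bound for an observable $f$, and that $Q^*(\theta)<\infty$. Then
\[
 \min\{\mu_h^+(f),\,1-\mu_h^+(f)\}\leq4Q(\theta).
\]
\end{prop}

\subsection{From a forbidden gap to an interface}
\label{sec:interface}

Given an attractive interaction and an observable $f$, we define
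\begin{equation}\label{eq:hc}
 h_c:=\inf\{r\in\R~|~\mu_r^+(f)>1/2\}.
\end{equation}
This number is finite. Indeed, the single-site conditional probabilities of a one tend uniformly to $1$ as $r\to+\infty$, and to $0$ as $r\to-\infty$. By (G2) and Lemma~\ref{lem:fields},
\begin{equation}\label{eq:identify}
 \mu_r^-(f)\leq1/2<\mu_r^+(f)\quad\Longrightarrow\quad h_c=r .
\end{equation}

\begin{prop}[Construction of the interface]\label{prop:interface}
Let $(P,\varphi)$ be a layering and let $\delta<1/2$. Suppose that $\mu_h^+(f)\in[0,\delta]\cup[1-\delta,1]$ for every bounded field $h$ invariant under $\ker\varphi$. Then there is a Gibbs measure $\nu$ at the field $h_c$, invariant under $\ker\varphi$, such that for all $x\in P$
\begin{equation}\label{eq:interface}
 \nu(f_x)\geq1-\delta\ \text{ if }\varphi(x)\leq0,\qquad \nu(f_x)\leq\delta\ \text{ if }\varphi(x)\geq1.
\end{equation}
Moreover, there are infinitely many extremal Gibbs measures at the field $h_c$.
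\end{prop}

\begin{proof}
By choosing a representative of each coset $Py$, we obtain a function $\psi:\G\to\Z$ with $\psi(xy)=\varphi(x)+\psi(y)$ for all $x\in P$ and $y\in\G$. Fix $\varepsilon>0$. For $k\in\Z$, define
\[
 h_k(y):=\begin{cases}h_c+\varepsilon&\text{if }\psi(y)+k\leq0,\\ h_c-\varepsilon&\text{otherwise,}\end{cases}
 \qquad\qquad m_k:=\mu_{h_k}^+(f).
\]
For $x\in P$ we have $h_k(x\,\cdot)=h_{k+\varphi(x)}$. Hence $h_k$ is invariant under $\ker\varphi$, and (G2) gives
\begin{equation}\label{eq:shift}
 \mu_{h_k}^+(f_x)=m_{k+\varphi(x)},\qquad x\in P .
\end{equation}

The fields $h_k$ are nonincreasing in $k$, and so is the sequence $m_k$. As $k\to\pm\infty$, the fields converge pointwise to $h_c\mp\varepsilon$. By (G4), (G1), Lemma~\ref{lem:fields} and~\eqref{eq:hc},
\[
 \lim_{k\to-\infty}m_k\geq\mu_{h_c+\varepsilon}^-(f)\geq\mu_{h_c+\varepsilon/2}^+(f)>\frac12,
 \qquad
 \lim_{k\to+\infty}m_k\leq\mu_{h_c-\varepsilon}^+(f)\leq\frac12 .
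\]
By assumption, no $m_k$ lies in $(\delta,1-\delta)$. There is therefore an integer $k_\varepsilon$ such that $m_k\geq1-\delta$ for $k\leq k_\varepsilon$ and $m_k\leq\delta$ for $k>k_\varepsilon$. In view of~\eqref{eq:shift}, the measure $\nu_\varepsilon:=\mu_{h_{k_\varepsilon}}^+$ satisfies~\eqref{eq:interface}.

Let $\nu$ be a limit point of $\nu_\varepsilon$ as $\varepsilon\to0$. It is invariant under $\ker\varphi$, and it satisfies~\eqref{eq:interface} because $f$ is local. The field of $\nu_\varepsilon$ differs from $h_c$ by $\varepsilon$ at every site, regardless of the value of $k_\varepsilon$. By (G4), $\nu$ is thus a Gibbs measure at the field $h_c$.

Finally, pick $t\in P$ with $\varphi(t)=1$. Translation by $t$ permutes the extremal Gibbs measures. If there were finitely many, some power $t^j$ with $j\geq1$ would fix all of them, and hence also $\nu$. This contradicts $\nu(f_o)\geq1-\delta>\delta\geq\nu(f_{t^j})$.
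\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and of its corollaries}
\label{sec:proofmain}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f(\s)=\s(o)$, $\eta=1/40$ and $\theta=e^{-0.95\kappa}$. By Theorem~\ref{thm:est}, there is $\kappa_0$ such that $Q^*(\theta)<\infty$ and $4Q(\theta)\leq\delta$ for all $\kappa\geq\kappa_0$. Every field invariant under $\ker\varphi$ is $M$-invariant. Propositions~\ref{prop:pair} and~\ref{prop:gap} thus verify the hypothesis of Proposition~\ref{prop:interface}, which proves (i).

If $\Phi$ is invariant under $\s\mapsto1-\s$, then $\mu_0^+(f)+\mu_0^-(f)=1$, so that $\mu_0^-(f)\leq1/2\leq\mu_0^+(f)$. The gap excludes $\mu_0^+(f)=1/2$, and~\eqref{eq:identify} gives $h_c=0$. This proves (ii).

Suppose now that $S=\{a^{\pm1},b^{\pm1}\}$ and $M\cong\Z^2$, so that $M$ is the square lattice. For a contour $U\ni o$, the edges dual to $\partial U$ form a self-avoiding polygon around $o$, of even length $n\geq4$. There are at most $n3^{n-1}$ such polygons. For $\kappa\geq2$ we have $3\theta\leq0.45\,e^{-0.95(\kappa-2)}$. Hence $Q^*(\theta)<\infty$ and
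\[
 4Q(\theta)\leq\frac43\,e^{-3.8(\kappa-2)}\sum_{n\geq4,\ n\text{ even}}n\,(0.45)^n\leq\frac13\,e^{-3(\kappa-2)},
\]
since the last sum is smaller than $0.232$. The same argument therefore applies with the stated value of $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zd}]
Apply the last part of Theorem~\ref{thm:main} with $P=\Z^d$, $S=\{\pm a,\pm b\}$ and $\kappa=2\beta\min\{J(a),J(b)\}$. A suitable $\varphi$ exists because $d\geq3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
(i) Let $\pi:\G\to\Z^3$ be a surjective homomorphism. Any generating set contains two elements $a,b$ whose images are linearly independent. The subgroup that they generate maps onto a copy of $\Z^2$, so it has superlinear growth. Composing $\pi$ with a surjection $\Z^3\to\Z$ that vanishes on $\pi(a)$ and $\pi(b)$, we get a layering with $P=\G$. Theorem~\ref{thm:main} now applies with $S=\{a^{\pm1},b^{\pm1}\}$ and $\kappa=2\beta$.

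(ii) A polycyclic group of Hirsch length $j\geq3$ has a finite-index subgroup $P$ with a series $\{o\}=P_0\lhd P_1\lhd\dots\lhd P_j=P$ whose factors are all isomorphic to $\Z$. Let $\varphi$ be the quotient map $P\to P/P_{j-1}\cong\Z$. The group $P_2\leq\ker\varphi$ is either $\Z^2$ or the Klein bottle group, so it contains elements $a,b$ that generate $\Z^2$. The last part of Theorem~\ref{thm:main} applies with $\kappa=2\beta$.

By Gromov's theorem~\cite{Gro81}, a group of polynomial growth has a nilpotent, hence polycyclic, subgroup of finite index. If the Hirsch length of this subgroup is at most two, then the growth degree is at most two. This justifies the claim about polynomial growth.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hc}}
\label{sec:proofhc}

We work in the setting of~\eqref{eq:hcint} and~\eqref{eq:hcdata}, with the layering $P=\G$, $\varphi=\ell/2$. Since $d\geq3$, the group $M=\ker\varphi\cong\Z^{d-1}$ has superlinear growth. By Theorem~\ref{thm:est} and Propositions~\ref{prop:hc} and~\ref{prop:gap}, the hypothesis of Proposition~\ref{prop:interface} holds for large $\lambda$, with a constant $\delta=\delta(\lambda)$ that tends to $0$ as $\lambda\to\infty$.

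Next we identify $h_c$. By Dobrushin's theorem~\cite{Dob68}, for large $\lambda$ the hard-core model has a Gibbs measure in which the origin is occupied with probability at least $3/4$. In this measure, $e_1$ is covered with probability at least $3/4$. In its translate by $e_1$, the site $e_1$ is occupied, hence uncovered, with probability at least $3/4$. Lemma~\ref{lem:even} and (G1) give $\mu_{\log\lambda}^-(f)\leq1/4$ and $\mu_{\log\lambda}^+(f)\geq3/4$. Thus $h_c=\log\lambda$ by~\eqref{eq:identify}.

Let $\bar\nu$ be the extension, given by Lemma~\ref{lem:even}, of the measure $\nu$ of Proposition~\ref{prop:interface}. It is a hard-core Gibbs measure invariant under $\ker\ell$. By~\eqref{eq:interface}, an odd site is covered with probability at least $1-\delta$ if $\ell\leq1$, and with probability at most $\delta$ if $\ell\geq3$. Hence an odd site with $\ell\geq3$ is occupied with probability at least $(1-\delta)\lambda/(1+\lambda)$. An even site with $\ell\leq0$ has all its neighbors covered, hence empty, with probability at least $1-2d\delta$. It is therefore occupied with probability at least $(1-2d\delta)\lambda/(1+\lambda)$. Both bounds tend to $1$ as $\lambda\to\infty$.

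No translation by a positive multiple of $2e_1$ preserves $\bar\nu$. As in the proof of Proposition~\ref{prop:interface}, there are then infinitely many extremal Gibbs measures. \qed

\section{Proof of auxiliary results}
\label{sec:auxproofs}

It remains to prove the three propositions of Section~\ref{sec:prelim}.

\subsection{Results on the probability of a contour}

The first two proofs share the following notation. Fix a contour $U$, a set $D\subseteq\partial U$ with $|\partial U\setminus D|\leq\eta|\partial U|$, and $c\in\{0,1\}$. Let $F$ run along a F\o lner sequence of $M$, and put
\[
 F^\circ:=\{y\in M~|~yu^{-1}\in F\text{ for all }u\in U\cup US\}.
\]
Then $|F^\circ|/|F|\to1$. We consider an arbitrary family $(\s_g)_{g\in F}$ with $\s_g\in gE(D,c)=E(gD,c)$ for all $g\in F$, and we bound its sorting gain from below.

\begin{proof}[Proof of Proposition~\ref{prop:pair}]
Let $d_s$ be the number of edges of the form $(u,us)$ in $D$. Fix $y\in F^\circ$ and $s\in S$, and look at the pair of values $(\s_g(y),\s_g(ys))$.
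\begin{itemize}
\item Each $(u,us)\in D$ gives an index $g=yu^{-1}\in F$ for which this pair is $(c,1-c)$.
\item Each $(u,us^{-1})\in D$ gives an index $g=y(us^{-1})^{-1}\in F$ for which this pair is $(1-c,c)$.
\end{itemize}
In each case, distinct edges give distinct indices. Let $A$ and $A'$ be the total numbers of indices with the pair $(c,1-c)$ and $(1-c,c)$, respectively. Then $A\geq d_s$ and $A'\geq d_{s^{-1}}$. Exactly $A+A'$ configurations disagree on $\{y,ys\}$ before sorting, and exactly $|A-A'|$ do so afterwards. Since $\Phi-\kappa\Phi^S$ is attractive,~\eqref{eq:gainpos} yields
\[
 \Delta[\Phi_{\{y,ys\}}]\geq\kappa\,\Delta[\Phi^S_{\{y,ys\}}]=2\kappa\min\{A,A'\}\geq2\kappa\min\{d_s,d_{s^{-1}}\}.
\]
An edge arises from at most two pairs $(y,s)$. The total gain on the edges $\{y,ys\}$ with $y\in F^\circ$ and $s\in S$ is thus at least $\kappa|F^\circ|\sum_s\min\{d_s,d_{s^{-1}}\}$. Writing $n_s=n_s(U)$ and using~\eqref{eq:balance}, we find
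\[
 \sum_{s\in S}\min\{d_s,d_{s^{-1}}\}\geq\sum_{s\in S}\bigl[n_s-(n_s-d_s)-(n_{s^{-1}}-d_{s^{-1}})\bigr]
 =|\partial U|-2|\partial U\setminus D|\geq(1-2\eta)|\partial U|.
\]
Proposition~\ref{prop:sorting} now gives
\[
 \mu_h^+(E(D,c))\leq\exp\bigl(-(1-2\eta)\kappa\,|\partial U|\,|F^\circ|/|F|\bigr),
\]
and we conclude by passing to the limit along the F\o lner sequence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hc}]
We use additive notation and write $n_{ij}:=n_{e_i-e_j}(U)$, with $n_{ii}:=0$. By~\eqref{eq:balance}, $n_{ij}=n_{ji}$. The quantity $|U\setminus(U-z)|$ is subadditive in $z$, so $n_{jk}\leq n_{ji}+n_{ik}$. Summing over $j\neq k$, we obtain
\begin{equation}\label{eq:alldir}
 \max_jn_{ij}\geq\frac{|\partial U|}{2d^2}=2\eta|\partial U|\qquad\text{for every }i.
\end{equation}
Orient each edge of $D$ from the endpoint at which $E(D,c)$ prescribes the value $1$ to the endpoint at which it prescribes $0$. Let $d_{ij}$ be the number of these edges with direction $e_i-e_j$. Since $n_{ij}=n_{ji}$, for both values of $c$ we have
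\begin{equation}\label{eq:dij}
 d_{ij}\geq n_{ij}-\eta|\partial U|.
\end{equation}

The configuration $\s_{(k)}$ covers an odd site $v$ if and only if some neighbor of $v$ is occupied in at least $k$ of the $\s_g$. Therefore $\sum_k\chi_v(\s_{(k)})=\max_{x\in B_v}\sum_g\s_g(x)$. Since $\s_g(x)\leq\chi_v(\s_g)$ for $x\in B_v$, it follows that
\begin{equation}\label{eq:orgain}
 \Delta[\chi_v]=\min_{x\in B_v}\bigl|\{g\in F~|~\chi_v(\s_g)=1,\ \s_g(x)=0\}\bigr| .
\end{equation}

Let $v=y+e_1$ with $y\in F^\circ$, and let $i\neq j$. Each of the $d_{ij}$ oriented edges $(u,u+e_i-e_j)$ gives a distinct index $g=y-u\in F$ such that $\s_g$ covers $v$ but does not cover $v+e_i-e_j$. The sites $v+e_i$ and $v-e_j$ are both neighbors of the latter site, so both are empty in $\s_g$. The set in~\eqref{eq:orgain} thus has at least $\max_{j\neq i}d_{ij}$ elements for $x=v+e_i$, and at least $\max_{i\neq j}d_{ij}$ elements for $x=v-e_j$. This accounts for all $2d$ neighbors of $v$. By~\eqref{eq:alldir} and~\eqref{eq:dij}, we conclude that $\Delta[\chi_v]\geq\eta|\partial U|$.

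Summing over $y\in F^\circ$, we may apply Proposition~\ref{prop:sorting} with $G=\eta|\partial U|\,|F^\circ|\log(1+\lambda)$. The claim follows in the limit along the F\o lner sequence.
\end{proof}

\subsection{Results on the density of a layer}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Write $\mu:=\mu_h^+$, which is $M$-invariant. We will prove that
\begin{equation}\label{eq:lro}
 \mu(f_o=1,\ f_x=0)\leq2Q(\theta)\qquad\text{for every }x\in M .
\end{equation}
This suffices. Indeed, by (G3) the left-hand side converges to $m(1-m)$ as $x\to\infty$, where $m=\mu(f)$, and $\min\{m,1-m\}\leq2m(1-m)$.

The Peierls bound concerns finite contours, whereas $o$ and $x$ might be separated by an infinite interface. We close such interfaces along the boundary of a F\o lner set and show that they are negligible on average.

\medskip\noindent
\textbf{Step 1: Closing the interfaces.} Let $F$ run along a F\o lner sequence of $M$, so that $|\partial F|=o(|F|)$. Set $\tilde f_y:=f_y$ for $y\in F$, and $\tilde f_y:=0$ for $y\in M\setminus F$. A \textit{cluster} is a maximal connected subset of $M$ on which $\tilde f$ is constant. For a finite cluster $C$, let $\hat C$ be the union of $C$ and the finite components of $M\setminus C$.

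The set $\hat C$ is a contour. Every edge of $\partial\hat C$ starts in $C$ and ends at a site where $\tilde f$ has the opposite value. In particular, the sets of oriented edges $\partial\hat C$ are disjoint for distinct finite clusters.

Let $\mathcal A$ be the set of oriented edges with exactly one endpoint in $F$, so that $|\mathcal A|=2|\partial F|$. The edges of $\partial\hat C\setminus\mathcal A$ have both endpoints in $F$. Hence, if $c$ is the value of $\tilde f$ on $C$, the event $E(\partial\hat C\setminus\mathcal A,c)$ occurs. We call a finite cluster $C$ \textit{artificial} if $\partial\hat C$ meets $\mathcal A$, and we define
\[
 T:=\sum_{C\text{ artificial}}|\partial\hat C| .
\]

\medskip\noindent
\textbf{Step 2: Artificial clusters are negligible.} By disjointness, the clusters with $|\partial\hat C\cap\mathcal A|>\eta|\partial\hat C|$ contribute at most $|\mathcal A|/\eta$ to $T$. For any other artificial cluster, the contour $U=\hat C$ contains the starting point of an edge of $\mathcal A$, and $D=\partial U\setminus\mathcal A$ satisfies $|\partial U\setminus D|\leq\eta|\partial U|$. This set $D$ is determined by $U$ and $F$, and $E(D,c)$ occurs for some $c$. The Peierls bound therefore gives
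\begin{equation}\label{eq:T}
 \mu(T)\leq|\mathcal A|\Bigl(\frac1\eta+2Q^*(\theta)\Bigr)=o(|F|).
\end{equation}

\medskip\noindent
\textbf{Step 3: Averaging over translates.} Fix a path $\gamma$ from $o$ to $x$ in $M$, with $L$ edges. All but $o(|F|)$ elements $g\in F$ satisfy $g\gamma\subset F$. Take such a $g$, and suppose that $f_g=1$ and $f_{gx}=0$.

The cluster $C$ of $g$ is contained in $F$, hence finite. If $gx\notin\hat C$, set $C_g:=C$. Otherwise the cluster $C'$ of $gx$ lies in a finite component of $M\setminus C$, and we set $C_g:=C'$. In this second case $g\notin\hat C'$, because $C$ is connected and adjacent to an infinite component of $M\setminus C$, and both sets avoid $C'$. In either case $\hat C_g$ contains exactly one of $g$ and $gx$, so $\partial\hat C_g$ contains an edge of $g\gamma$, with one of its two orientations.

If $C_g$ is not artificial, then $E(\partial U,1)$ occurs for a contour $U\ni g$, or $E(\partial U,0)$ occurs for a contour $U\ni gx$. This has probability at most $2Q(\theta)$. On the other hand, a given edge lies on $g\gamma$ for at most $2L$ values of $g$, so $C_g$ is artificial for at most $2LT$ values of $g$. Summing over $g$ and using the invariance of $\mu$, we get
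\[
 \bigl(|F|-o(|F|)\bigr)\,\mu(f_o=1,\ f_x=0)\leq2Q(\theta)|F|+2L\,\mu(T).
\]
Together with~\eqref{eq:T}, this proves~\eqref{eq:lro}.
\end{proof}

\section{Conclusions and future work}
\label{sec:future}

We have shown that, in an attractive system, the existence of a rigid interface can be read off from the couplings within one layer. This extends Dobrushin's theorem to all irreducible summable translation-invariant ferromagnets in dimension at least three, with a threshold that depends on two couplings only. Mirror symmetry is replaced by invariance along the layer and by the balance identity~\eqref{eq:balance}.

Several questions are not answered here. We do not know whether the conclusion holds as soon as the isolated layer is ordered, as it does in van Beijeren's setting. Our states are constructed through vanishing fields, and we have not proved that they are themselves extremal or that they arise from flat boundary conditions. The method also needs a layer of superlinear growth whose edges join translates of a single site. It does not cover general periodic graphs, nor the Heisenberg group with its two standard generators, where the horizontal edges form one-dimensional chains. Adding the commutator to the generators brings the latter example within the scope of Theorem~\ref{thm:main}. Without it, any pinning of the interface would presumably be of entropic origin.

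\appendix
\section{}
\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:fields}]
Let $\rho^\pm(r):=\mu_r^\pm(\s(o))$. For a finite set $\La$, let $b_\La$ be the sum of $\|\Phi_B\|_\infty$ over the sets $B$ that meet both $\La$ and its complement. Then
\[
 b_\La\leq\sum_{B\ni o}\|\Phi_B\|_\infty\,|\{x\in\La~|~xB\not\subset\La\}|,
\]
which is $o(|\La|)$ along a F\o lner sequence of $\G$, by dominated convergence.

Let $p$ and $p'$ be the marginals on $\La$ of $\mu_r^+$ and $\mu_{r'}^-$. Each differs by a factor between $e^{-2b_\La}$ and $e^{2b_\La}$ from the corresponding measure with free boundary condition. Hence, up to an error of at most $4b_\La$, the function $\log(p'/p)$ equals $(r'-r)\sum_{x\in\La}\s(x)$ plus a constant. It follows that
\[
 0\leq\sum_{\s\in\{0,1\}^\La}\bigl(p'(\s)-p(\s)\bigr)\log\frac{p'(\s)}{p(\s)}
 \leq(r'-r)\bigl(\rho^-(r')-\rho^+(r)\bigr)|\La|+8b_\La ,
\]
and so $\rho^+(r)\leq\rho^-(r')$ whenever $r<r'$.

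The open intervals $(\rho^-(r),\rho^+(r))$ are therefore disjoint, and all but countably many are empty. Choose $r''\in(r,r')$ with $\rho^-(r'')=\rho^+(r'')$. The measures $\mu_{r''}^-\preceq\mu_{r''}^+$ have the same one-site marginals, so they coincide. By (G2), $\mu_r^+\preceq\mu_{r''}^+=\mu_{r''}^-\preceq\mu_{r'}^-$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:even}]
Let $\La$ be a finite set of even sites, and let $\La'$ be a finite set of odd sites that contains all the neighbors of $\La$. Consider the hard-core measure in $\La\cup\La'$ with a given boundary condition. Summing over the occupation of a site $v\in\La'$ produces the factor $(1+\lambda)^{1-\chi_v}$. The even spins in $\La$ thus have a law proportional to $e^{-H_{\La,\log\lambda}}$, which depends only on the even spins outside $\La$. Given the even spins, the uncovered sites of $\La'$ are independently occupied with probability $\lambda/(1+\lambda)$. This proves the first claim.

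In the extended measure of the second claim, the odd spins outside $\La'$ are conditionally independent of the spins in $\La\cup\La'$, given the even spins outside $\La$. Its conditional law in $\La\cup\La'$ is therefore the one just described. Since sets of this form exhaust $\Z^d$, it is a hard-core Gibbs measure.
\end{proof}

\end{document}
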